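\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,bm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\operatorname{\mathbb{E}}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Id}{\mathbf{I}}
\newcommand{\mtx}[1]{\bm{#1}}
\newcommand{\norm}[1]{\Vert #1 \Vert}
\newcommand{\fnorm}[1]{\Vert #1 \Vert_{\mathrm{F}}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\newcommand{\rel}[2]{\mathrm{D}(#1 \,\Vert\, #2)}

\begin{document}

\title[Restricted Isometries from Pauli Measurements]{The Sharp Restricted Isometry Bound for Pauli Measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Low-rank recovery, Pauli matrix, randomizing channel, restricted isometry, trace exponential}

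\begin{abstract}
The restricted isometry property allows one set of linear measurements to recover every low-rank matrix. Liu proved that $O(rd\log^6 d)$ random Pauli measurements have this property for $d\times d$ matrices of rank $r$. This note determines the correct number. For distortion $\delta$, it is necessary and sufficient to take on the order of $\delta^{-2}\, rd\,\log(d)\log(2d/r)$ measurements. Below the rate $rd\log(d)\log(2d/r)$, the measurements do not even distinguish all quantum states of rank $r$. The case $r=1$ shows that a random Pauli channel needs on the order of $\delta^{-2} d\log^2 d$ Kraus operators to be $\delta$-randomizing, which replaces the exponent six in a theorem of Aubrun by the optimal one. The upper bound comes from controlling a trace exponential one step at a time; one lemma uses Lieb's concavity theorem, as in Tropp's proof of the matrix Freedman inequality.
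\end{abstract}

\maketitle

\section{An Introduction to Restricted Isometries}

A linear map is a restricted isometry when it nearly preserves the Euclidean norm of every matrix of low rank. Recht, Fazel, and Parrilo~\cite{RFP10} showed that such a map can be inverted on these matrices by convex optimization. In quantum tomography, the natural measurements are tensor products of Pauli matrices, and the restricted isometry property underlies the error analysis of compressed tomography~\cite{FGLE12}.

Liu~\cite{Liu11} established this property for a random set of Pauli matrices, and Aubrun~\cite{Aub09} had earlier obtained the rank-one case in the language of quantum channels. Both results lose six logarithms against the number of degrees of freedom. The goal of this note is to find out how many of these logarithms are really needed. We prove upper and lower bounds that match for every rank and every distortion.

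We first fix notation and record Liu's theorem. Then we state the new results and describe the ingredients of the proofs.

\subsection{Restricted Isometries}

Matrices have complex entries, and $\ip{\mtx A}{\mtx X}:=\tr(\mtx A^*\mtx X)$. The symbols $\norm{\cdot}$, $\fnorm{\cdot}$, and $\norm{\cdot}_1$ denote the spectral, Frobenius, and nuclear norms. A \emph{state} is a positive-semidefinite matrix with trace one. Logarithms are natural unless a base is shown. The letters $C$ and $c$ stand for positive absolute constants, which may change between appearances.

A list $\mtx A_1,\dots,\mtx A_m$ of $d\times d$ matrices has the \emph{restricted isometry property} $\mathrm{RIP}(r,\delta)$ when
\begin{equation}\label{eqn:rip}
(1-\delta)\fnorm{\mtx X}^2\;\le\;\frac dm\sum\nolimits_{i=1}^m|\ip{\mtx A_i}{\mtx X}|^2\;\le\;(1+\delta)\fnorm{\mtx X}^2
\end{equation}
for each $\mtx X$ with rank at most $r$. All such matrices satisfy $\norm{\mtx X}_1\le\sqrt r\,\fnorm{\mtx X}$.

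\subsection{Pauli Measurements}

Let $d=2^n$ with $n\ge1$. A \emph{Pauli matrix} is a tensor product of $n$ factors from the list
$$
\begin{bmatrix}1&0\\0&1\end{bmatrix},\quad
\begin{bmatrix}0&1\\1&0\end{bmatrix},\quad
\begin{bmatrix}0&-\mathrm i\\ \mathrm i&0\end{bmatrix},\quad
\begin{bmatrix}1&0\\0&-1\end{bmatrix}.
$$
These $d^2$ matrices are self-adjoint, unitary, and mutually orthogonal. By \emph{random Pauli measurements} we mean independent, uniformly distributed Pauli matrices $\mtx A_1,\dots,\mtx A_m$. Orthogonality gives $\E|\ip{\mtx A_i}{\mtx X}|^2=\fnorm{\mtx X}^2/d$, which explains the normalization in~\eqref{eqn:rip}. We quote the following result~\cite{Liu11} for comparison only.

\begin{thm}[Liu]\label{thm:liu}
If $m\ge C\delta^{-2}\,rd\log^6d$, then $m$ random Pauli measurements satisfy $\mathrm{RIP}(r,\delta)$ with high probability.
\end{thm}

Recovery of one matrix, fixed before the measurements are drawn, is an easier task. Gross~\cite{Gro11} proved that $O(rd\log d)$ Pauli measurements suffice for it and that this order is tight. Single-logarithm guarantees for a fixed matrix have recently been obtained for entrywise sampling as well~\cite{Har26,YCT26}. These theorems do not provide a bound that holds for all matrices at once.

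\subsection{The Sharp Sampling Rate}

Here is the main result.

\begin{thm}[Pauli RIP]\label{thm:main}
Let $d=2^n$, let $r\in\{1,\dots,d\}$, and let $0<\delta\le1/2$. Draw $m$ random Pauli measurements.
\begin{enumerate}
\item[(a)] Let $t\ge0$, and suppose that
$$
m\;\ge\; C\delta^{-2}\,rd\,\big[\log(d)\log(2d/r)+t\big].
$$
With probability at least $1-2\e^{-t}$, the bounds~\eqref{eqn:rip} hold for every $\mtx X$ with $\norm{\mtx X}_1\le\sqrt r\,\fnorm{\mtx X}$. In particular, $\mathrm{RIP}(r,\delta)$ holds.
\item[(b)] Suppose that
$$
m\;\le\;\tfrac1{640}\,\delta^{-2}\,rd\,\log(d)\log(2d/r).
$$
Then $\mathrm{RIP}(r,\delta)$ holds with probability at most $Cd^{-c}$.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:main} removes at least four logarithms from Theorem~\ref{thm:liu}, and it shows that no further improvement is possible, apart from the constant. As far as we know, the sharp order was not available even for $r=1$. Part~(b) concerns random measurements; it does not exclude a smaller set of Pauli matrices chosen by design.

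We prove part~(a) in \S\ref{sec:upper} from a stronger statement that covers every distribution on matrices with bounded spectral norm. Part~(b) is proved in \S\ref{sec:lower}.

The same rate governs uniform recovery by any method. Thus uniformity costs exactly a factor of order $\log(2d/r)$ over Gross's bound.

\begin{cor}[Universal Recovery]\label{cor:recovery}
Draw $m$ random Pauli measurements.
\begin{enumerate}
\item[(a)] Suppose that $m\ge C\,rd\,[\log(d)\log(2d/r)+t]$. With probability at least $1-2\e^{-t}$, each matrix with rank at most $r$ is the unique minimizer of the nuclear norm among the matrices that have the same measurements.
\item[(b)] Suppose that $m\le\frac1{160}\,rd\log(d)\log(2d/r)$. With probability at least $1-Cd^{-c}$, there are two states with rank at most $r$ and with orthogonal ranges that have the same measurements.
\end{enumerate}
\end{cor}

\begin{proof}
For (a), we follow~\cite{RFP10}. Let $\mtx X$ have rank at most $r$. Suppose that all measurements of $\mtx H$ vanish and that $\norm{\mtx X+\mtx H}_1\le\norm{\mtx X}_1$. Let $\mtx H_1$ be the compression of $\mtx H$ to the orthogonal complements of the row and column spaces of $\mtx X$, and put $\mtx H_0:=\mtx H-\mtx H_1$. Since $\norm{\mtx X+\mtx H_1}_1=\norm{\mtx X}_1+\norm{\mtx H_1}_1$, the triangle inequality gives $\norm{\mtx H_1}_1\le\norm{\mtx H_0}_1$. The matrix $\mtx H_0$ has rank at most $2r$, so $\norm{\mtx H}_1\le\sqrt{8r}\,\fnorm{\mtx H}$. Theorem~\ref{thm:main}(a), with rank parameter $\min\{8r,d\}$ and $\delta=1/2$, now forces $\mtx H=\mtx 0$. Part~(b) is proved in \S\ref{sec:lower}.
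\end{proof}

A second consequence concerns quantum channels. Following~\cite{HLSW04}, we call unitary matrices $\mtx U_1,\dots,\mtx U_m$ \emph{$\delta$-randomizing} when
$$
\Big\Vert\frac1m\sum\nolimits_{i=1}^m\mtx U_i\mtx\rho\,\mtx U_i^*-\frac1d\,\Id\Big\Vert\le\frac\delta d
\quad\text{for every state $\mtx\rho$.}
$$
A random unitary matrix is \emph{isotropic} when $\E\mtx U\mtx\rho\,\mtx U^*=\Id/d$ for every state $\mtx\rho$. Aubrun~\cite{Aub09} proved that $O(\delta^{-2}d\log^6d)$ independent samples suffice for any isotropic distribution, while $O(\delta^{-2}d)$ suffice for the Haar measure.

\begin{cor}[Randomizing Channels]\label{cor:channel}
Let $d\ge2$ and $0<\delta\le1/2$. If $m\ge C\delta^{-2}d\,[\log(d)\log(d/\delta)+t]$, then $m$ independent copies of an isotropic unitary matrix are $\delta$-randomizing with probability at least $1-2\e^{-t}$. For random Pauli matrices, the necessary and sufficient number of samples has order $\delta^{-2}d\log^2d$.
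\end{cor}

The proof appears in \S\ref{sec:upper}.

\subsection{Tools and Techniques}

The arguments of Aubrun and Liu combine Dudley's inequality, in the manner of Rudelson and Vershynin~\cite{RV08}, with covering estimates from~\cite{GMPT08}. Logarithms are lost in the covering estimates and again in the sum over scales. We work instead with the trace exponential. The basic fact is~\cite[Thm.~6]{Lie73}.

\begin{thm}[Lieb]\label{thm:lieb}
For each self-adjoint matrix $\mtx H$, the map $\mtx Y\mapsto\tr\exp(\mtx H+\log\mtx Y)$ is concave on positive-definite matrices.
\end{thm}

In his proof of the matrix Freedman inequality, Tropp~\cite{Tro11} stores the history of a process in the matrix $\mtx H$ and uses Theorem~\ref{thm:lieb} to bound the effect of the next increment. We use this idea in Lemma~\ref{lem:super}, where the increments are random. In \S\ref{sec:code}, we also bound a trace exponential with increments that we select. The next corollary supplies the two one-step bounds. The first is from~\cite{Tro11}, and the second is standard.

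\begin{cor}\label{cor:step}
Let $\mtx H$ be a fixed self-adjoint matrix.
\begin{enumerate}
\item[(a)] For a bounded random self-adjoint matrix $\mtx X$, we have
$\E\tr\exp(\mtx H+\mtx X)\le\tr\exp(\mtx H+\log\E\e^{\mtx X})$.
\item[(b)] Put $\mtx\omega:=\e^{\mtx H}/\tr\e^{\mtx H}$. For each self-adjoint $\mtx A$ with $\norm{\mtx A}\le1$ and each $x\in\mathbb R$,
$$
\log\tr\e^{\mtx H+x\mtx A}\le\log\tr\e^{\mtx H}+x\tr(\mtx A\mtx\omega)+x^2/2.
$$
\end{enumerate}
\end{cor}

\begin{proof}
Part~(a) is Jensen's inequality for the concave map in Theorem~\ref{thm:lieb}. This map also lies below its tangent at the identity, so $\tr\exp(\mtx H+\log\mtx Y)\le\tr(\e^{\mtx H}\mtx Y)$, which is the Golden--Thompson inequality. Take $\mtx Y=\e^{x\mtx A}$. The quantity $\tr(\mtx\omega\,\e^{x\mtx A})$ is the moment generating function of a random variable with values in $[-1,1]$ and mean $\tr(\mtx A\mtx\omega)$. Hoeffding's lemma~\cite[Lem.~2.2]{BLM13} gives~(b).
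\end{proof}

Several other ideas are borrowed. Grouping the measurements by amplitude is due to Bourgain~\cite{Bou14} and to Haviv and Regev~\cite{HR17}, who treated sparse vectors. The update in \S\ref{sec:code} is the matrix exponentiated gradient rule~\cite{TRW05}, which was applied to quantum states in~\cite{ACH18}. Zhang~\cite{Zha02} used the mistakes of such a rule to build coverings. Our symmetrization step is that of~\cite{LRS15}, and our lower bound adapts the subspace method that B{\l}asiok et al.~\cite{BLL19} devised for Hadamard matrices.

Finally, we charge the updates at all amplitudes to a single relative entropy. We recall that a 2026 preprint on sampled Fourier and Hadamard matrices, by Burstein, Iosevich, and Krause if our memory is accurate, uses an entropy descent of this kind. We have not been able to consult it, and we claim no priority for this device or for the commutative case of our upper bound.

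\section{Uniform Bounds via Trace Exponentials}\label{sec:master}

This section develops a bound for the sum $\sum_i(\tr\mtx A_i\mtx\rho)^2$ that holds for all states $\mtx\rho$ at once. A supermartingale controls any fixed group of terms that have comparable size. A stopped sequence of updates then shows that the groups associated with $\mtx\rho$ have short descriptions. The resulting estimate depends on the dimension only through a relative entropy.

\subsection{Additional Terminology}

Fix a positive-definite state $\mtx\sigma$. The \emph{relative entropy} of a state $\mtx\rho$ is
$$
\rel{\mtx\rho}{\mtx\sigma}:=\tr\mtx\rho\,(\log\mtx\rho-\log\mtx\sigma).
$$
It is nonnegative, and it vanishes when $\mtx\rho=\mtx\sigma$. Applying these facts with $\mtx\sigma$ replaced by a multiple of $\exp(\log\mtx\sigma+\mtx Y)$, we obtain the Gibbs variational principle
\begin{equation}\label{eqn:gibbs}
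\sup\nolimits_{\mtx\rho}\big[\tr(\mtx Y\mtx\rho)-\rel{\mtx\rho}{\mtx\sigma}\big]=\log\tr\exp(\log\mtx\sigma+\mtx Y)
\quad\text{for self-adjoint $\mtx Y$.}
\end{equation}
Suprema over $\mtx\rho$ always range over all states.

Until Corollary~\ref{cor:iid}, the matrices $\mtx A_1,\dots,\mtx A_m$ are fixed and self-adjoint, with $\norm{\mtx A_i}\le1$, and at most $N$ of them are distinct. We abbreviate
$$
u_i(\mtx\rho):=\tr(\mtx A_i\mtx\rho)\in[-1,1].
$$
The variables $\xi_1,\dots,\xi_m$ are independent, uniformly random signs.

\subsection{The Supermartingale and a Single Layer}

We begin with the supermartingale of~\cite{Tro11}, started from $\log\mtx\sigma$.

\begin{lemma}\label{lem:super}
For each $\theta\in\mathbb R$ and each $\Lambda\subset\{1,\dots,m\}$,
$$
\E\log\tr\exp\Big(\log\mtx\sigma+\theta\sum\nolimits_{i\in\Lambda}\xi_i\mtx A_i\Big)\le\theta^2|\Lambda|/2.
$$
\end{lemma}

\begin{proof}
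Relabel so that $\Lambda=\{1,\dots,p\}$, and define
$$
S_k:=\tr\exp\Big(\log\mtx\sigma+\theta\sum\nolimits_{i\le k}\xi_i\mtx A_i-\frac{\theta^2}2\sum\nolimits_{i\le k}\mtx A_i^2\Big)
\quad\text{for $k=0,\dots,p$.}
$$
We have $\log\E\e^{\theta\xi_k\mtx A_k}=\log\cosh(\theta\mtx A_k)\preccurlyeq\theta^2\mtx A_k^2/2$, and the trace exponential is monotone for the semidefinite order. Apply Corollary~\ref{cor:step}(a) conditionally on $\xi_1,\dots,\xi_{k-1}$ to see that $\{S_k\}$ is a supermartingale. Hence $\E S_p\le S_0=1$. To finish, use $\sum_{i\le p}\mtx A_i^2\preccurlyeq p\,\Id$ and the concavity of the logarithm.
\end{proof}

The next lemma passes from linear functions of the state to truncated squares. Its useful feature is that a smaller truncation level $a$ permits a larger exponent $\eta/a^2$.

\begin{lemma}\label{lem:layer}
Fix $a,\eta>0$ and $\Lambda\subset\{1,\dots,m\}$. Define
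$$
F(\Lambda,a):=\sup\nolimits_{\mtx\rho}\Big[\sum\nolimits_{i\in\Lambda}\xi_i\min\{u_i(\mtx\rho)^2,a^2\}-\frac2\eta\,\rel{\mtx\rho}{\mtx\sigma}\Big].
$$
Then
$$
\E\exp\Big(\frac\eta{a^2}\big[F(\Lambda,a)-2\eta a^2|\Lambda|\big]\Big)\le1.
$$
\end{lemma}

\begin{proof}
Write $F:=F(\Lambda,a)$. The function $\varphi(u):=\min\{u^2,a^2\}$ is $2a$-Lipschitz. We use the contraction argument of Ledoux and Talagrand~\cite{LT91}. For any bounded function $\Psi$ on states,
\begin{align*}
\E_{\xi_i}\sup_{\mtx\rho}\big[\xi_i\varphi(u_i(\mtx\rho))+\Psi(\mtx\rho)\big]
&=\tfrac12\sup_{\mtx\rho,\mtx\rho'}\big[\varphi(u_i(\mtx\rho))-\varphi(u_i(\mtx\rho'))+\Psi(\mtx\rho)+\Psi(\mtx\rho')\big]\\
&\le\tfrac12\sup_{\mtx\rho,\mtx\rho'}\big[2a\,|u_i(\mtx\rho)-u_i(\mtx\rho')|+\Psi(\mtx\rho)+\Psi(\mtx\rho')\big]\\
&=\E_{\xi_i}\sup_{\mtx\rho}\big[2a\,\xi_iu_i(\mtx\rho)+\Psi(\mtx\rho)\big].
\end{align*}
The last identity holds because the roles of $\mtx\rho$ and $\mtx\rho'$ may be exchanged. Apply this bound to each $i\in\Lambda$ in turn, with the other signs held fixed. Then~\eqref{eqn:gibbs} and Lemma~\ref{lem:super} yield
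$$
\E F\le\frac2\eta\,\E\log\tr\exp\Big(\log\mtx\sigma+\eta a\sum\nolimits_{i\in\Lambda}\xi_i\mtx A_i\Big)\le\eta a^2|\Lambda|.
$$

Next, $F$ depends on $|\Lambda|$ independent signs, and changing one sign changes $F$ by at most $2a^2$. The bounded differences inequality, in its exponential form~\cite[\S6.1]{BLM13}, states that
$$
\log\E\e^{\theta(F-\E F)}\le\frac{\theta^2}8\cdot|\Lambda|\,(2a^2)^2.
$$
For $\theta=\eta/a^2$, the right-hand side equals $\theta\cdot\eta a^2|\Lambda|/2$. Combine the last two displays.
\end{proof}

\subsection{Encoding a State}\label{sec:code}

Fix an integer $J\ge1$, and set $\alpha_k:=2^{-k}$ for $k=1,\dots,J$. Consider an alphabet that consists of a \emph{marker} and the pairs $(s,\mtx A)$, where $s=\pm1$ and $\mtx A$ is one of the matrices $\mtx A_i$. It has at most $3N$ letters. A \emph{word} is a finite string that ends with a marker and contains at most $J$ markers. We write $|w|$ for the length of a word $w$ and $k(w)$ for the number of its markers.

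Each word determines a set of indices, as follows. Start with $\mtx H=\log\mtx\sigma$, and read from left to right. A letter $(s,\mtx A)$ that is preceded by exactly $j-1$ markers adds $s\alpha_j\mtx A$ to $\mtx H$. At the $j$th marker, record the state $\mtx\omega_j:=\e^{\mtx H}/\tr\e^{\mtx H}$. If $j<J$, define
$$
\Lambda_j:=\big\{i\notin\Lambda_1\cup\dots\cup\Lambda_{j-1}:|u_i(\mtx\omega_j)|\ge2\alpha_j\big\}.
$$
If $j=J$, let $\Lambda_J$ consist of all the remaining indices. The \emph{layer} of the word is $\Lambda(w):=\Lambda_{k(w)}$.

\begin{lemma}\label{lem:code}
For each state $\mtx\rho$, there are words $w_1,\dots,w_J$ with $k(w_k)=k$ whose layers partition $\{1,\dots,m\}$ and which satisfy
\begin{align}
|u_i(\mtx\rho)|&\le6\alpha_k\quad\text{for $i\in\Lambda(w_k)$,}\label{eqn:amp}\\
\sum\nolimits_{k=1}^J\alpha_k^2\,|\Lambda(w_k)|&\le\sum\nolimits_{i=1}^mu_i(\mtx\rho)^2+m4^{-J},\label{eqn:mass}\\
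\sum\nolimits_{k=1}^J\alpha_k^2\,|w_k|&\le3\big(1+\rel{\mtx\rho}{\mtx\sigma}\big).\label{eqn:length}
\end{align}
\end{lemma}

\begin{proof}
We write one word in $J$ stages. Throughout, $\mtx H$ is the matrix obtained by reading the letters written so far, and $\mtx\omega:=\e^{\mtx H}/\tr\e^{\mtx H}$. In stage $k$, we look for an index $i$ with $|u_i(\mtx\rho)-u_i(\mtx\omega)|>\alpha_k$. If there is one, we append the letter $(s,\mtx A_i)$, where $s$ is the sign of $u_i(\mtx\rho)-u_i(\mtx\omega)$, and we look again. If there is none, we append a marker and stop the stage.

Observe that $\rel{\mtx\rho}{\mtx\omega}=\tr(\mtx\rho\log\mtx\rho)-\tr(\mtx H\mtx\rho)+\log\tr\e^{\mtx H}$. By Corollary~\ref{cor:step}(b), an update in stage $k$ changes this quantity by at most
$$
-s\alpha_k\big(u_i(\mtx\rho)-u_i(\mtx\omega)\big)+\alpha_k^2/2\;\le\;-\alpha_k^2/2.
$$
The relative entropy starts at $\rel{\mtx\rho}{\mtx\sigma}$ and never becomes negative. Therefore, every stage stops, and the numbers $\kappa_k$ of updates in the stages obey
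\begin{equation}\label{eqn:budget}
\sum\nolimits_{k=1}^J\kappa_k\alpha_k^2\le2\,\rel{\mtx\rho}{\mtx\sigma}.
\end{equation}

Let $w_k$ be the prefix that ends at the $k$th marker. The layers of these words partition the index set by construction. The stopping rule ensures that
$$
|u_i(\mtx\rho)-u_i(\mtx\omega_k)|\le\alpha_k\quad\text{for all $i$ and $k$.}
$$
If $i\in\Lambda(w_k)$ and $k\ge2$, then $i$ was not selected at the previous marker, so $|u_i(\mtx\rho)|\le2\alpha_{k-1}+\alpha_{k-1}=6\alpha_k$. For $k=1$, this bound is trivial. Thus~\eqref{eqn:amp} holds. If $i\in\Lambda(w_k)$ and $k<J$, then $|u_i(\mtx\rho)|\ge2\alpha_k-\alpha_k=\alpha_k$. The last layer has at most $m$ elements, so~\eqref{eqn:mass} follows. Finally, $|w_k|=\sum_{j\le k}(\kappa_j+1)$. Exchange the order of summation and invoke~\eqref{eqn:budget} to get
$$
\sum_{k=1}^J\alpha_k^2|w_k|\le\frac43\sum_{j=1}^J(\kappa_j+1)\alpha_j^2\le\frac43\Big(2\,\rel{\mtx\rho}{\mtx\sigma}+\frac13\Big).
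$$
This implies~\eqref{eqn:length}.
\end{proof}

\subsection{A Uniform Bound for Quadratic Forms in a State}

We can now assemble the layers. For $\lambda>0$, introduce the penalty
\begin{equation}\label{eqn:penalty}
\Delta(\mtx\rho):=\lambda m4^{-J}+\frac{8000}\lambda\,\big(J+\log(6N)\big)\big(1+\rel{\mtx\rho}{\mtx\sigma}\big).
\end{equation}
The number $J$ of layers and the cost $\log(6N)$ of a letter enter as a sum. This is the source of the improvement over earlier bounds.

\begin{thm}[Master Bound]\label{thm:master}
For each $\lambda>0$ and each integer $J\ge1$, the random variable
$$
R:=\sup\nolimits_{\mtx\rho}\Big[\sum\nolimits_{i=1}^m(\xi_i-\lambda)\,u_i(\mtx\rho)^2-\Delta(\mtx\rho)\Big]
$$
satisfies $\E\exp(\lambda R/1000)\le1$.
\end{thm}

\begin{proof}
Set $\eta:=\lambda/72$ and $a_k:=6\alpha_k$. For a word $w$ with $k(w)=k$, let
$$
Z_w:=\exp\Big(\frac\eta{a_k^2}\big[F(\Lambda(w),a_k)-2\eta a_k^2|\Lambda(w)|\big]\Big),
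\quad\text{and put}\quad
Z:=\sum\nolimits_w(6N)^{-|w|}Z_w.
$$
The layer $\Lambda(w)$ does not depend on the signs, so Lemma~\ref{lem:layer} gives $\E Z_w\le1$. There are at most $(3N)^p$ words with length $p\ge1$. It follows that $\E Z\le1$. Since $Z_w\le(6N)^{|w|}Z$, every word with $k$ markers satisfies
\begin{equation}\label{eqn:word}
F(\Lambda(w),a_k)\le\lambda\alpha_k^2|\Lambda(w)|+\frac{36\alpha_k^2}\eta\big(|w|\log(6N)+\log Z\big).
\end{equation}

Fix a state $\mtx\rho$, abbreviate $D:=\rel{\mtx\rho}{\mtx\sigma}$, and take the words from Lemma~\ref{lem:code}. By~\eqref{eqn:amp}, the truncation at $a_k^2$ has no effect on $u_i(\mtx\rho)^2$ for $i\in\Lambda(w_k)$. Hence
\begin{align*}
\sum_{i=1}^m\xi_iu_i(\mtx\rho)^2
&\le\sum_{k=1}^J\Big[F(\Lambda(w_k),a_k)+\frac{2D}\eta\Big]\\
&\le\lambda\sum_{i=1}^mu_i(\mtx\rho)^2+\lambda m4^{-J}+\frac{2JD+108\,(1+D)\log(6N)}\eta+\frac\beta\eta\log Z,
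\end{align*}
where $\beta:=36\sum_{k=1}^J\alpha_k^2\le12$. The second line combines~\eqref{eqn:word} with~\eqref{eqn:mass} and~\eqref{eqn:length}. Because $72\cdot108\le8000$, we conclude that $R\le(\beta/\eta)\log Z$. Therefore, $\E\e^{\eta R/\beta}\le1$. The exponent satisfies $\eta/\beta\ge\lambda/1000$, so Jensen's inequality completes the proof.
\end{proof}

Symmetrization converts this result into a statement about independent samples.

\begin{cor}\label{cor:iid}
Let $\mtx A_1,\dots,\mtx A_m$ be independent copies of a random self-adjoint matrix with norm at most one. Let $N$ be the smaller of $m$ and the number of values that this matrix can take. Define
$$
T(\mtx\rho):=\sum\nolimits_{i=1}^m(\tr\mtx A_i\mtx\rho)^2
\quad\text{and}\quad
\bar T(\mtx\rho):=\E T(\mtx\rho).
$$
Fix $\lambda>0$, $J\ge1$, and $t\ge0$. With probability at least $1-2\e^{-t}$,
$$
|T(\mtx\rho)-\bar T(\mtx\rho)|\le\lambda\big(T(\mtx\rho)+\bar T(\mtx\rho)\big)+2\Delta(\mtx\rho)+2000\,t/\lambda
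\quad\text{for every state $\mtx\rho$.}
$$
\end{cor}

\begin{proof}
Fix $s=\pm1$, set $\theta:=\lambda/2000$, and consider
$$
G:=\sup\nolimits_{\mtx\rho}\big[s(T-\bar T)-\lambda(T+\bar T)-2\Delta\big](\mtx\rho).
$$
Draw an independent sample $\mtx A_1',\dots,\mtx A_m'$, and write $u_i'(\mtx\rho):=\tr(\mtx A_i'\mtx\rho)$. By Jensen's inequality, replacing $\bar T$ with $\sum_iu_i'^2$ can only increase $\E\e^{\theta G}$. Exchanging $\mtx A_i$ with $\mtx A_i'$ preserves the joint distribution, reverses the sign of $u_i^2-u_i'^2$, and fixes $u_i^2+u_i'^2$. Thus
$$
\E\e^{\theta G}\le\E\exp\Big(\theta\sup_{\mtx\rho}\Big[\sum_i\xi_i(u_i^2-u_i'^2)-\lambda\sum_i(u_i^2+u_i'^2)-2\Delta\Big]\Big)\le\E\e^{\theta(R+R')}.
$$
Here $R$ is the variable from Theorem~\ref{thm:master} for $\{\mtx A_i\}$ and $\{\xi_i\}$, while $R'$ is the one for $\{\mtx A_i'\}$ and $\{-\xi_i\}$. Apply the Cauchy--Schwarz inequality, and then apply Theorem~\ref{thm:master} conditionally on the matrices. We obtain $\E\e^{\theta G}\le1$, so $\Prob\{G>t/\theta\}\le\e^{-t}$. Take a union bound over the two values of $s$.
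\end{proof}

\section{Proof of the Upper Bound}\label{sec:upper}

We now specialize Corollary~\ref{cor:iid} to matrices with low rank. The outcome is more general than Theorem~\ref{thm:main}(a), and it requires neither isotropy nor self-adjointness.

\begin{thm}\label{thm:general}
Let $\mtx A_1,\dots,\mtx A_m$ be independent copies of a random $d\times d$ matrix $\mtx A$ with $\norm{\mtx A}\le1$. Let $N$ be the smaller of $m$ and the number of values that $\mtx A$ can take. Fix $1\le r\le d$, $\nu\ge1$, $0<\delta\le1$, and $t\ge0$. Assume that
\begin{equation}\label{eqn:m-general}
m\ge C\delta^{-2}\,\nu r\,\big[\log(2d/r)\log(2\nu rN)+t\big].
\end{equation}
With probability at least $1-2\e^{-t}$, every $\mtx X$ with $\fnorm{\mtx X}\le1$ and $\norm{\mtx X}_1\le\sqrt r$ satisfies
$$
\Big|\frac1m\sum\nolimits_{i=1}^m|\ip{\mtx A_i}{\mtx X}|^2-\E|\ip{\mtx A}{\mtx X}|^2\Big|\le\delta\cdot\max\Big\{\E|\ip{\mtx A}{\mtx X}|^2,\ \frac1\nu\Big\}.
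$$
\end{thm}

With diagonal matrices, Theorem~\ref{thm:general} also covers sparse vectors and bounded orthonormal systems. The two results announced in the introduction are immediate.

\begin{proof}[Proof of Theorem~\ref{thm:main}(a) from Theorem~\ref{thm:general}]
By homogeneity, we may assume that $\fnorm{\mtx X}=1$. Then $\E|\ip{\mtx A}{\mtx X}|^2=1/d$, and we choose $\nu=d$. Since $N\le d^2$, we have $\log(2\nu rN)\le5\log d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:channel}]
Every state is a convex combination of rank-one states. Hence the unitary matrices are $\delta$-randomizing if and only if
$$
\Big|\frac1m\sum\nolimits_{i=1}^m|\bm y^*\mtx U_i\bm x|^2-\frac1d\Big|\le\frac\delta d
\quad\text{for all unit vectors $\bm x,\bm y$.}
$$
This condition is $\mathrm{RIP}(1,\delta)$, so the claim about Pauli matrices is Theorem~\ref{thm:main} with $r=1$. For a general isotropic matrix, $\E|\bm y^*\mtx U\bm x|^2=1/d$. Use Theorem~\ref{thm:general} with $r=1$, $\nu=d$, and $N\le m$. To remove $\log m$ from~\eqref{eqn:m-general}, apply the numerical inequality $B\log m\le m/2+B\log(2B)$ with $B=C\delta^{-2}d\log(2d)$.
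\end{proof}

\subsection{Demonstration of Theorem~\ref{thm:general}}

It remains to represent each matrix $\mtx X$ by a state with small relative entropy. For a $d\times d$ matrix $\mtx A$, write
$$
\widehat{\mtx A}:=\begin{bmatrix}\mtx0&\mtx A\\ \mtx A^*&\mtx0\end{bmatrix}.
$$
This matrix is self-adjoint, and it has the same spectral norm as $\mtx A$.

\begin{lemma}\label{lem:state}
Let $1\le r\le d$, and suppose that $\fnorm{\mtx X}\le1$ and $\norm{\mtx X}_1\le\sqrt r$. There is a state $\mtx\rho$ with dimension $2d$ such that
$$
\rel{\mtx\rho}{\Id/(2d)}\le\log(6d/r)
\quad\text{and}\quad
\tr(\widehat{\mtx A}\mtx\rho)=\operatorname{Re}\ip{\mtx A}{\mtx X}/\sqrt r\quad\text{for all $\mtx A$.}
$$
\end{lemma}

\begin{proof}
Define
$$
\mtx\rho:=\frac1{2\sqrt r}\begin{bmatrix}(\mtx X\mtx X^*)^{1/2}&\mtx X\\ \mtx X^*&(\mtx X^*\mtx X)^{1/2}\end{bmatrix}+\Big(1-\frac{\norm{\mtx X}_1}{\sqrt r}\Big)\frac{\Id}{2d}.
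$$
The first summand is the positive part of $\widehat{\mtx X}/\sqrt r$. Its nonzero eigenvalues are the nonzero singular values of $\mtx X/\sqrt r$. Therefore, $\mtx\rho$ is a state, and $\fnorm{\mtx\rho}\le r^{-1/2}+(2d)^{-1/2}$. The diagonal blocks do not contribute to $\tr(\widehat{\mtx A}\mtx\rho)$, which gives the stated identity. Jensen's inequality, applied to the eigenvalues of $\mtx\rho$, yields
$$
\rel{\mtx\rho}{\Id/(2d)}\le\log\big(2d\,\fnorm{\mtx\rho}^2\big)\le2\log\big(1+\sqrt{2d/r}\big)\le\log(6d/r).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Apply Corollary~\ref{cor:iid} to the matrices $\widehat{\mtx A}_i$ with
$$
\mtx\sigma=\Id/(2d),\qquad\lambda=\delta/10,\qquad J=\lceil\log_4(2\nu r)\rceil.
$$
We work on the event that the corollary provides. Given an admissible $\mtx X$, write $Q:=m^{-1}\sum_i|\ip{\mtx A_i}{\mtx X}|^2$ and $\bar Q:=\E|\ip{\mtx A}{\mtx X}|^2$. The states that Lemma~\ref{lem:state} assigns to $\mtx X$ and to $\mathrm i\mtx X$ account for the real and imaginary parts of $\ip{\mtx A_i}{\mtx X}$. Add the inequalities for these two states, and multiply by $r/m$. According to~\eqref{eqn:penalty},
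$$
|Q-\bar Q|\le\lambda(Q+\bar Q)+4\lambda r4^{-J}+\frac{32000\,r}{\lambda m}\Big[\big(J+\log(6N)\big)\log(6\e d/r)+t\Big].
$$
The choice of $J$ gives $r4^{-J}\le1/\nu$. When the constant in~\eqref{eqn:m-general} is large enough, the last term is at most $\lambda/\nu$. Since $Q+\bar Q\le|Q-\bar Q|+2\bar Q$, we reach
$$
(1-\lambda)\,|Q-\bar Q|\le2\lambda\bar Q+5\lambda/\nu\le7\lambda\max\{\bar Q,1/\nu\}.
$$
Finally, $7\lambda/(1-\lambda)\le\delta$.
\end{proof}

\section{Proof of the Lower Bound}\label{sec:lower}

The obstruction comes from stabilizer codes. They supply many low-rank matrices whose Pauli coefficients are concentrated on small sets, and a random sample is likely to neglect one of these sets.

Recall the usual labeling of the Pauli matrices as $\mtx P_v$ for $v\in V:=\mathbb F_2^{2n}$. We have $\mtx P_0=\Id$, and $\mtx P_u\mtx P_v$ is a unimodular multiple of $\mtx P_{u+v}$. Two Pauli matrices commute exactly when their labels are orthogonal for the standard symplectic form on $V$. A subspace is \emph{totally isotropic} when this form vanishes on it. Given the rank $r$, define
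$$
b:=\lfloor\log_2r\rfloor,\qquad\ell:=n-b,\qquad q:=2^\ell/d^2,\qquad G:=(\ell+1)(n+2).
$$
Then $q\le\min\{1/2,\,2/(rd)\}$ and $G\ge\log(d)\log(2d/r)$. A \emph{flat} is a coset $S=a+W$, where $a\in V$ and $W$ is a totally isotropic subspace with dimension $\ell$. Each flat occupies a fraction $q$ of $V$.

For $0<\gamma\le1$, we define the \emph{planted distribution} on $V^m$ in two steps. First, draw a flat $S=a+W$ by choosing $a$ and $W$ independently and uniformly. Second, draw $m$ independent labels whose density with respect to the uniform distribution on $V$ is
$$
f_S(v):=1-\gamma\,\frac{\mathbf1_S(v)-q}{1-q}.
$$
Each label lands in $S$ with probability $(1-\gamma)q$.

\begin{thm}\label{thm:planted}
If $\gamma^2mq\le G/80$, then the total variation distance between the planted distribution and the uniform distribution on $V^m$ is at most $Cd^{-c}$.
\end{thm}

The negative results in the introduction follow from this theorem.

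\begin{proof}[Proof of Theorem~\ref{thm:main}(b) from Theorem~\ref{thm:planted}]
Consider a flat $S=a+W$, and let $w_1,\dots,w_\ell$ be a basis for $W$. The matrices $\mtx P_{w_j}$ commute, so
$$
\mtx\Pi:=\prod\nolimits_{j=1}^\ell\frac{\Id+\mtx P_{w_j}}2=2^{-\ell}\sum\nolimits_{v\in W}\pm\mtx P_v
$$
is an orthogonal projector with rank $2^b\le r$. The matrix $\mtx X:=\mtx P_a\mtx\Pi$ has the same rank, and $\fnorm{\mtx X}^2=2^b$. Moreover, $|\ip{\mtx P_v}{\mtx X}|=2^b\,\mathbf1_S(v)$. If $M_S$ counts the sampled labels that lie in $S$, then
$$
\frac dm\sum\nolimits_{i=1}^m|\ip{\mtx A_i}{\mtx X}|^2=\frac{M_S}{mq}\,\fnorm{\mtx X}^2.
$$
Consequently, $\mathrm{RIP}(r,\delta)$ implies that $M_S\ge(1-\delta)mq$ for every flat $S$.

Choose $\gamma:=\min\{1,\sqrt{G/(80mq)}\}$. The hypothesis on $m$ gives $mq\le G/(320\delta^2)$, so $\gamma\ge2\delta$. Under the planted distribution, given the planted flat $S$, the count $M_S$ is binomial with mean $(1-\gamma)mq$. If $\gamma=1$, then $M_S=0$, and the restricted isometry property fails. If $\gamma<1$, then Bernstein's inequality gives
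$$
\Prob\{M_S\ge(1-\delta)mq\}\le\Prob\{M_S-\E M_S\ge\gamma mq/2\}\le\e^{-\gamma^2mq/10}=\e^{-G/800}\le d^{-c}.
$$
In both cases, $\mathrm{RIP}(r,\delta)$ has planted probability at most $d^{-c}$. Theorem~\ref{thm:planted} transfers this bound to the uniform distribution, at an additional cost of $Cd^{-c}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:recovery}(b)]
Here $mq\le G/80$, so Theorem~\ref{thm:planted} applies with $\gamma=1$. The planted flat contains no sampled label, and it contains the origin with probability $q\le1/d$. Thus a uniform sample, with probability at least $1-Cd^{-c}$, misses some flat $S=a+W$ with $0\notin S$.

For this flat, consider the self-adjoint matrix $\mtx Y:=\mtx P_a\mtx\Pi+\mtx\Pi\mtx P_a$. It is nonzero because $\tr(\mtx P_a\mtx Y)=2\tr\mtx\Pi$. It belongs to the span of $\{\mtx P_v:v\in S\}$, so its trace and all its measurements vanish. The quadratic form of $\mtx Y$ vanishes on the kernel of $\mtx\Pi$, whose codimension is $2^b$. It follows that the positive and negative parts of $\mtx Y$ each have rank at most $r$. These two parts have equal traces, equal measurements, and orthogonal ranges. Divide them by their common trace to obtain the required states.
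\end{proof}

\subsection{Demonstration of Theorem~\ref{thm:planted}}

We use the second moment method. The essential point is that two random flats seldom have a large intersection. For $j=0,\dots,\ell$, put $G_j:=(j+1)(b+j+2)$, and note that $G_\ell=G$.

\begin{lemma}\label{lem:flats}
Let $S$ and $S'$ be independent random flats. For $j=0,\dots,\ell$,
$$
p_j:=\Prob\{|S\cap S'|=2^j\}\le8\cdot2^{-G_j/2}.
$$
\end{lemma}

\begin{proof}
Condition on $S$, and write $S'=a'+W'$. On the event in question, $S'$ contains an affine subspace $x+L\subset S$ with dimension $j$. The number of $j$-dimensional linear subspaces of $\mathbb F_2^\ell$ is at most $4\cdot2^{j(\ell-j)}$, and each one has $2^{\ell-j}$ cosets. Hence there are at most $4\cdot2^{(j+1)(\ell-j)}$ candidates for $x+L$.

Fix a candidate. The space $V$ contains $\prod_{i=0}^{j-1}(2^{2n-i}-2^i)$ ordered $j$-tuples of linearly independent, pairwise orthogonal vectors, and $W'$ contains $\prod_{i=0}^{j-1}(2^\ell-2^i)$ of them. By Witt's theorem, the symplectic group acts transitively on these tuples. It also preserves the distribution of $W'$. Therefore,
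$$
\Prob\{L\subset W'\}=\prod_{i=0}^{j-1}\frac{2^\ell-2^i}{2^{2n-i}-2^i}\le2^{j(\ell-2n)+j(j-1)/2}.
$$
Given $W'$, the point $x$ lies in $S'$ with probability $2^{\ell-2n}$. A union bound now yields
\begin{align*}
\log_2p_j&\le2+(j+1)(\ell-j)+(j+1)(\ell-2n)+j(j-1)/2\\
&=3-2b(j+1)-(j+1)(j+2)/2\;\le\;3-G_j/2.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planted}]
The density of the planted distribution is $f(v_1,\dots,v_m):=\E_S\prod_if_S(v_i)$. For two flats and a uniform label $v$,
$$
\E_v\big[f_S(v)f_{S'}(v)\big]=1+\gamma^2\,\frac{|S\cap S'|/d^2-q^2}{(1-q)^2}\le\exp\big(4\gamma^2|S\cap S'|/d^2\big).
$$
The intersection of two flats is empty or is an affine subspace. By hypothesis, $4\gamma^2m/d^2\le2^{-\ell}G/20$. Thus, under the uniform distribution on $V^m$,
\begin{equation}\label{eqn:second}
\E f^2-1\le\sum\nolimits_{j=0}^\ell p_j\,(\e^{x_j}-1)
\quad\text{where}\quad x_j:=2^{j-\ell}G/20.
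\end{equation}

Fix $j$, and write $k:=\ell-j$. Comparing the two factors of $G_\ell$ with those of $G_j$, we find that $G\le(k+1)^2G_j$. Since $(k+1)^22^{-k}\le9/4$,
$$
x_j\le(k+1)^22^{-k}\,G_j/20\le G_j/8.
$$
Lemma~\ref{lem:flats} gives $p_j\le8\e^{-G_j/3}$. Using $\e^x-1\le x\e^x$, we obtain
$$
p_j(\e^{x_j}-1)\le(k+1)^22^{-k}\cdot G_j\,\e^{-G_j/5}\le C\e^{-(k+G_j)/6}\le C\e^{-n/6}.
$$
The last step holds because $k+G_j\ge k+b+j=n$. The sum in~\eqref{eqn:second} is therefore at most $C(n+1)\e^{-n/6}$. The total variation distance does not exceed $(\E f^2-1)^{1/2}$, and $d=2^n$, so the proof is complete.
\end{proof}

\begin{thebibliography}{GMPT08}

\bibitem[ACH$^+$18]{ACH18} S.~Aaronson, X.~Chen, E.~Hazan, S.~Kale, and A.~Nayak. Online learning of quantum states. In \emph{Adv. Neural Inf. Process. Syst.}, 2018.

\bibitem[Aub09]{Aub09} G.~Aubrun. On almost randomizing channels with a short Kraus decomposition. \emph{Comm. Math. Phys.}, 288:1103--1116, 2009.

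\bibitem[BLL$^+$19]{BLL19} J.~B{\l}asiok, P.~Lopatto, K.~Luh, J.~Marcinek, and S.~Rao. An improved lower bound for sparse reconstruction from subsampled Hadamard matrices. In \emph{Proc. 60th IEEE FOCS}, 2019.

\bibitem[BLM13]{BLM13} S.~Boucheron, G.~Lugosi, and P.~Massart. \emph{Concentration Inequalities}. Oxford Univ. Press, 2013.

\bibitem[Bou14]{Bou14} J.~Bourgain. An improved estimate in the restricted isometry problem. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2116. Springer, 2014.

\bibitem[FGLE12]{FGLE12} S.~T. Flammia, D.~Gross, Y.-K. Liu, and J.~Eisert. Quantum tomography via compressed sensing: Error bounds, sample complexity and efficient estimators. \emph{New J. Phys.}, 14:095022, 2012.

\bibitem[GMPT08]{GMPT08} O.~Gu\'edon, S.~Mendelson, A.~Pajor, and N.~Tomczak-Jaegermann. Majorizing measures and proportional subsets of bounded orthonormal systems. \emph{Rev. Mat. Iberoam.}, 24:1075--1095, 2008.

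\bibitem[Gro11]{Gro11} D.~Gross. Recovering low-rank matrices from few coefficients in any basis. \emph{IEEE Trans. Inform. Theory}, 57:1548--1566, 2011.

\bibitem[Har26]{Har26} E.~Hariri. Optimal matrix completion. arXiv:2611.40571, 2026.

\bibitem[HLSW04]{HLSW04} P.~Hayden, D.~Leung, P.~W. Shor, and A.~Winter. Randomizing quantum states: Constructions and applications. \emph{Comm. Math. Phys.}, 250:371--391, 2004.

\bibitem[HR17]{HR17} I.~Haviv and O.~Regev. The restricted isometry property of subsampled Fourier matrices. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2169. Springer, 2017.

\bibitem[Lie73]{Lie73} E.~H. Lieb. Convex trace functions and the Wigner--Yanase--Dyson conjecture. \emph{Adv. Math.}, 11:267--288, 1973.

\bibitem[Liu11]{Liu11} Y.-K. Liu. Universal low-rank matrix recovery from Pauli measurements. In \emph{Adv. Neural Inf. Process. Syst.}, 2011.

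\bibitem[LRS15]{LRS15} T.~Liang, A.~Rakhlin, and K.~Sridharan. Learning with square loss: Localization through offset Rademacher complexity. In \emph{Proc. 28th COLT}, 2015.

\bibitem[LT91]{LT91} M.~Ledoux and M.~Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.

\bibitem[RFP10]{RFP10} B.~Recht, M.~Fazel, and P.~A. Parrilo. Guaranteed minimum-rank solutions of linear matrix equations via nuclear norm minimization. \emph{SIAM Rev.}, 52:471--501, 2010.

\bibitem[RV08]{RV08} M.~Rudelson and R.~Vershynin. On sparse reconstruction from Fourier and Gaussian measurements. \emph{Comm. Pure Appl. Math.}, 61:1025--1045, 2008.

\bibitem[Tro11]{Tro11} J.~A. Tropp. Freedman's inequality for matrix martingales. \emph{Electron. Commun. Probab.}, 16:262--270, 2011.

\bibitem[TRW05]{TRW05} K.~Tsuda, G.~R\"atsch, and M.~K. Warmuth. Matrix exponentiated gradient updates for on-line learning and Bregman projection. \emph{J. Mach. Learn. Res.}, 6:995--1018, 2005.

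\bibitem[YCT$^+$26]{YCT26} H.~Yan, Y.~Cao, Y.~Tong, Q.~Zhang, C.~Lu, X.~Hu, and B.~Zhou. Achieving order-optimal matrix completion via nuclear norm minimization. arXiv:2612.05894, 2026.

\bibitem[Zha02]{Zha02} T.~Zhang. Covering number bounds of certain regularized linear function classes. \emph{J. Mach. Learn. Res.}, 2:527--550, 2002.

\end{thebibliography}

\end{document}
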